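# The Batchelor cascade and the $k^{-4}$ field spectrum for the randomly forced Vlasov–Poisson system in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the small-scale spectrum of the one-dimensional Vlasov–Poisson system driven by a smooth, white-in-time electric field. The data may be large, the forcing arbitrarily weak, and the interaction of either sign. The $L^2$ mass of the distribution function reaches frequency $e^{\lambda t+o(t)}$ at time $t$, with an explicit $\lambda>0$. Collisions of strength $\nu$ remove it abruptly at time $|\log\nu|/2\lambda$. In cumulative form, the time-integrated spectrum of the self-consistent field follows the $k^{-4}$ law predicted in plasma physics, with a prefactor that does not depend on the forcing. The proof combines dispersion estimates for two and three particles, a commutator bound, and explicit correctors for the direction of the wave vector.

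**Keywords:** stochastic Vlasov–Poisson system, phase-space cascade, Batchelor spectrum, Lagrangian chaos.

**MSC 2020:** 35Q83, 35R60, 37H15, 76F25.

## 1 Introduction

In this paper, we study how a randomly stirred plasma transfers its fluctuations to small scales. The particles move on the circle $\mathbb T=\mathbb R/2\pi\mathbb Z$. They are accelerated by their own field $E$ and by an external field $\partial_tW$, which is smooth in space and white in time. Weak collisions are modelled by a diffusion in velocity of strength $\nu\in[0,1]$. The distribution function $f(t,x,v)$ then solves

$$
\begin{aligned}
&df+(v\,\partial_xf+E\,\partial_vf)\,dt+\partial_vf\circ dW=\nu\,\partial_v^2f\,dt,\qquad f(0)=f_0,\\
&\partial_xE=\gamma\Big(\rho-\frac1{2\pi}\Big),\qquad \int_{\mathbb T}E\,dx=0,\qquad \rho=\int_{\mathbb R}f\,dv .
\end{aligned}\tag{1.1}
$$

The coupling constant $\gamma\in\mathbb R$ is positive for a plasma and negative for gravitating matter. The case $\gamma=0$ describes test particles.

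For $\nu=0$ the norm $\|f\|_{L^2}$ is conserved, and the question is how it is distributed over frequencies. For $\zeta=(k,\eta)\in\mathbb Z\times\mathbb R$ put

$$
\hat f(t,k,\eta)=\iint e^{-ikx-i\eta v}f\,dx\,dv,\qquad \rho_k=\hat f(t,k,0),\qquad E_k=\frac1{2\pi}\int e^{-ikx}E\,dx .
$$

The *mean spectrum* is the measure $\mu_t$ on $\mathbb Z\times\mathbb R$ with density $(2\pi)^{-2}\,\mathbb E|\hat f(t,\zeta)|^2$. Its total mass is $\mathbb E\|f(t)\|_{L^2}^2$.

Formal calculations for test particles [AS18, N+24], and a scaling theory for the self-consistent plasma [N+25], predict a cascade like that of Batchelor [Bat59]:

- the spectrum is homogeneous of degree $-2$ in $\zeta$;
- the field spectrum decays like $k^{-4}$;
- collisions act after a time of order $|\log\nu|$.

We prove these predictions for (1.1), the first two in cumulative form, and we compute the constants. Our assumptions are the following.

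**Assumption 1.1.** With independent Brownian motions $\beta^n,\tilde\beta^n$,

$$
W(t,x)=\sum_{n\ge1}\sqrt{2q_n}\,\big(\beta^n_t\cos nx+\tilde\beta^n_t\sin nx\big).
$$

The numbers $q_n\ge0$ are not all zero, and $\sum n^6q_n<\infty$.

**Assumption 1.2.** The datum $f_0$ is a deterministic probability density with $f_0\le C_0e^{-c_0v^2}$ for some $C_0,c_0>0$.

A single forced mode of any amplitude is allowed. The datum need not be continuous, stable, or close to an equilibrium.

There are three difficulties. First, $f$ is not a passive quantity. The field $E$ depends on the whole history of the noise, and it could trap particles and suppress the stretching. We exclude this by a cancellation between triples of particles, which is special to one dimension. Second, we have no uniform Lipschitz bound on $E$ for large times. We use a commutator estimate that needs only $\partial_xE\in L^2$. Third, the field spectrum is the trace of the phase-space spectrum on the line $\eta=0$, which has measure zero. We reach it with multipliers that jump across this line.

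The constants in our results are

$$
\kappa=\sum_{n\ge1}n^2q_n,\qquad \lambda=\frac{\sqrt\pi}{\Gamma(1/6)}\Big(\frac{3\kappa}2\Big)^{1/3},\qquad \tau=\frac{\pi}{\sqrt3\,\lambda},\qquad t_\nu=\frac{|\log\nu|}{2\lambda},
$$

with $t_0=\infty$. We also need the probability density

$$
p(u)=\frac1{\kappa\tau}\int_0^\infty\exp\Big(-\frac{r(u-r/2)^2}{\kappa}-\frac{r^3}{12\kappa}\Big)\,dr,\qquad u\in\mathbb R. \tag{1.2}
$$

We write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.

**Theorem 1.3.** *Let $\gamma\in\mathbb R$, let Assumptions 1.1 and 1.2 hold, and let $f$ be the solution of (1.1).*

*(i) (Exponential cascade.) As $T\to\infty$, uniformly in $\nu\in[0,1]$,*

$$
\sup_{0\le t\le T}\ \mu_t\big\{\zeta:\ |\log\langle\zeta\rangle-\lambda t|>T^{0.99}\big\}\longrightarrow0 .
$$

*(ii) (Dissipation time.) For each $\delta\in(0,1)$, as $\nu\to0$,*

$$
\mathbb E\|f((1-\delta)t_\nu)\|_{L^2}^2\to\|f_0\|_{L^2}^2,\qquad \mathbb E\|f((1+\delta)t_\nu)\|_{L^2}^2\to0 .
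$$

*(iii) (Spectra.) Put $N_*=\min\{N,e^{\lambda T},\nu^{-1/2}\}$, and let $I\subseteq\mathbb R$ be an interval. As $T\to\infty$, uniformly in $N\ge1$ and $\nu\in[0,1]$,*

$$
\int_0^T\mu_t\big\{|\zeta|\le N,\ -k/\eta\in I\big\}\,dt=\frac{\|f_0\|_{L^2}^2}{\lambda}\Big(\int_Ip\,du\Big)\log N_*+o(T), \tag{1.3}
$$

$$
\frac1{4\pi^2}\int_0^T\sum_{|k|\le N}|k|\,\mathbb E|\rho_k|^2\,dt=\frac{\sqrt3}{\pi}\,\|f_0\|_{L^2}^2\log N_*+o(T). \tag{1.4}
$$

*In particular, the self-consistent field satisfies*

$$
\int_0^T\sum_{|k|\le N}|k|^3\,\mathbb E|E_k|^2\,dt=\frac{\sqrt3}{\pi}\,\gamma^2\,\|f_0\|_{L^2}^2\log N_*+o(T). \tag{1.5}
$$

The same $\lambda$ governs the separation of trajectories. For $\nu=0$, let $\Phi_t$ be the flow of the characteristics of (1.1).

**Theorem 1.4.** *In the setting of Theorem 1.3, let $\nu=0$ and $f_0\in C^1$. Almost surely,*

$$
\lim_{t\to\infty}\frac1t\log\|D\Phi_t(z)\|=\lambda\quad\text{for almost every $z$ with }f_0(z)>0,
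$$

*and $\liminf_{t\to\infty}t^{-1}\log\|\nabla_{x,v}f(t)\|_{L^r}\ge\lambda$ for every $1\le r\le\infty$.*

**Remark 1.5.** Formulas (1.3) and (1.5) are cumulative versions of the laws

$$
\int\frac{\mathbb E|\hat f(t,k,\eta)|^2}{4\pi^2}\,dt\approx\frac{\|f_0\|_{L^2}^2}{2\lambda}\,\frac{p(-k/\eta)}{\eta^2},\qquad
\int\mathbb E|E_k|^2\,dt\approx\frac{\sqrt3}{2\pi}\,\frac{\gamma^2\|f_0\|_{L^2}^2}{k^4}.
$$

They give these laws after summation over any part of the inertial range whose logarithmic width is comparable to $T$. We do not prove them mode by mode.

The rate $\lambda$ does not depend on $\gamma$, because at late times the stretching comes from the forcing. Higher dimensions and unforced turbulence, which the theory in [N+25] also addresses, are not covered here.

### 1.1 Comments on the literature

The test-particle model was introduced by Adkins and Schekochihin [AS18], who found its stationary spectrum by a formal calculation. Nastac et al. [N+24] developed the picture of a constant flux of $\|f\|_{L^2}^2$ and predicted the logarithmic time scale for smooth forcing. The extension to self-consistent fields in [N+25] is phenomenological and supported by simulations. Eyink [Eyi18] discusses the broader question of entropy cascades in nearly collisionless plasmas. We know of no earlier proof of Theorem 1.3, even for $\gamma=0$.

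On the rigorous side, Bedrossian and Papathanasiou [BP22] proved local well-posedness for Vlasov–Poisson systems in stochastic fields. Delarue, Flandoli and Vincenzi [DFV14] showed that such noise prevents the collapse of point charges. The nonlinear Landau damping theorem of Mouhot and Villani [MV11] concerns small perturbations of stable equilibria without forcing.

For passive scalars in stochastic fluids, Lagrangian chaos and a cumulative Batchelor law are due to Bedrossian, Blumenthal and Punshon-Smith [BBP22a, BBP22b]. See [GY25] for the smooth Kraichnan model. For spatially rough noise, anomalous dissipation and regularization are known for passive scalars [DGP25] and for some active scalars [GLP26]. In those works the roughness of the noise dominates at small scales. In (1.1) the noise is smooth, and the self-consistent force acts at the same order as the noise at every scale.

Several ingredients of the proof have earlier versions.

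- For $\gamma=0$ the linearized characteristics solve the Schrödinger equation with a white noise potential at zero energy. The density $p$, the rate $1/\tau$ and the exponent $\lambda$ go back to Frisch and Lloyd [FL60], Halperin [Hal65], and Derrida and Gardner [DG84].
- Computing Lyapunov exponents from the projective process is the method of Khasminskii [Kha67].
- Logarithmic regularity estimates for transport by Sobolev fields are due to Crippa and De Lellis [CDL08] and Léger [Lég18].
- Multipliers that produce the $H^{1/2}$ norm of velocity averages appear in Jabin, Lin and Tadmor [JLT22].
- The functional in Lemma 3.2 is a variant of Bony's [Bon87]. The cancellation in Lemma 3.1 is related to the classical observation that the Lenard–Balescu collision term vanishes in one dimension.

### 1.2 Structure of the paper

Section 2 fixes the notation and constructs the solution. Section 3 shows that the density becomes uniform in time average. Section 4 derives a balance law for the spectrum and determines the distribution of the direction of the wave vector. The two theorems are proved in Section 5.

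## 2 Notation and preliminaries

Let $M=\|f_0\|_{L^\infty}$ and $\bar\rho=1/2\pi$. Unless stated otherwise, constants depend only on $\gamma$, $(q_n)$, $M$ and fixed test functions. Terms $o(\cdot)$ may also depend on $f_0$. Neither depends on $\nu$ or $N$. We write $\mu_t(m)=\int m\,d\mu_t$.

We relabel the noise as $W=\sum_j\sigma_j(x)\beta^j_t$ and put $D=\sum q_n$. Then $\sum_j\sigma_j^2=2D$ and $\sum_j(\sigma_j')^2=2\kappa$.

Let $K$ and $U$ be the periodic functions given on $(0,2\pi)$ by

$$
K(x)=\frac{\pi-x}{2\pi},\qquad U(x)=\frac{(\pi-x)^2}{4\pi}.
$$

Then $K$ is odd, $U$ is Lipschitz, $U'=-K$ and $K'=\delta_0-\bar\rho$. The field is $E=\gamma K*\rho$, so $|E|\le|\gamma|/2$.

We denote by $\mathcal M$ the centered Hardy–Littlewood maximal operator, applied to periodic functions on the line. It is bounded on $L^2(\mathbb T)$. Convolution with an even, radially decreasing function $\Xi\ge0$ is dominated pointwise by $\|\Xi\|_{L^1}\mathcal M$. See [Ste70, Chapters I and III].

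**Definition 2.1.** Let $Z_0$ have density $f_0$, and let $B$ be a Brownian motion, with $Z_0$, $B$ and $W$ independent. A *solution* of (1.1) is a process $f$ adapted to $W$ with two properties. First, $\rho$ is almost surely bounded on bounded time intervals. Second, $f(t)$ is the conditional density, given $W$, of the solution $Z_t=(X_t,V_t)$ of

$$
dX=V\,dt,\qquad dV=E(t,X)\,dt+\sum_j\sigma_j(X)\,d\beta^j+\sqrt{2\nu}\,dB,\qquad E=\gamma K*\rho. \tag{2.1}
$$

Itô's formula and conditioning on $W$ give, for each $\zeta$,

$$
d\hat f=\big(k\,\partial_\eta\hat f-(D+\nu)\eta^2\hat f-i\eta\,\widehat{Ef}\big)\,dt-i\eta\sum_j\widehat{\sigma_jf}\,d\beta^j. \tag{2.2}
$$

This is the Fourier transform of the Itô form of (1.1). Note that $|\hat f|\le1$, and that $|\partial_\eta\hat f|\le\iint|v|f$ has finite expectation.

**Lemma 2.2.** *There is a unique global solution, and $0\le f\le M$. If $\nu=0$ and $f_0$ is continuous, then $\Phi_t$ is an area-preserving $C^1$ diffeomorphism and $f(t)\circ\Phi_t=f_0$.*

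*Proof.* Fix $T$ and a path $W\in C([0,T];H^3)\subset C([0,T];C^2)$. In this proof constants may also depend on $T$, this path, $C_0$ and $c_0$. Put $\mathcal W=W+\sqrt{2\nu}B$ and $b=1+\sqrt\nu\sup_{[0,T]}|B|$.

Let $E$ be continuous, Lipschitz in $x$, and bounded by $|\gamma|/2$. In the variable $P=V-\mathcal W(t,X)$, the SDE in (2.1) is the ordinary differential equation

$$
\dot X=P+\mathcal W(t,X),\qquad \dot P=E(t,X)-\partial_xW(t,X)\,\big(P+\mathcal W(t,X)\big). \tag{2.3}
$$

Its vector field is divergence free, so the flow $\Phi_t$ preserves area. By Gronwall's lemma, $|V_t|\le C(|V_0|+b)$ and $|V_0|\le C(|V_t|+b)$. Hence

$$
f_0\circ\Phi_t^{-1}(x,v)\le C_0\exp\big(-c_0(|v|/C-b)_+^2\big). \tag{2.4}
$$

The conditional density $f(t)$ is the average of $f_0\circ\Phi_t^{-1}$ over $B$. Therefore $f\le M$ and $\rho\le C$. The new field $\mathcal FE=\gamma K*\rho$ is continuous, and its Lipschitz constant in $x$ is bounded independently of $E$.

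Take two fields $E,\tilde E$ with this Lipschitz bound, and put $\delta=\int_0^t\|E-\tilde E\|_{L^\infty}ds$. Gronwall's lemma gives $|X_t-\tilde X_t|\le e^{C(|V_t|+b)}\delta$. Moreover,

$$
|K(x-X_t)-K(x-\tilde X_t)|\le|X_t-\tilde X_t|+\mathbf 1_{\{\operatorname{dist}(x,X_t)\le|X_t-\tilde X_t|\}}.
$$

We integrate this using (2.4) and $\mathbb Ee^{Cb}<\infty$. The result is $\|\mathcal FE(t)-\mathcal F\tilde E(t)\|_{L^\infty}\le C\delta$. So the Picard iteration converges to a unique fixed point, which is adapted to $W$.

If $\nu=0$ and $f_0$ is continuous, then $\rho$ is continuous by (2.4). The vector field in (2.3) is then $C^1$ in $(X,P)$, and so is its flow. ∎

## 3 Dispersion estimates for the forced system

Let $Z^1,Z^2,Z^3$ solve (2.1) with the same $W$ and independent copies of $(Z_0,B)$. Given $W$, they are independent with density $f(t)$. Write $X^{ij}=X^i-X^j$ and $V^{ij}=V^i-V^j$. We use three facts.

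- The velocities have bounded drift and bounded covariance.
- The pair $(X^{12},V^{12})$ has a density bounded by $M$.
- The quadratic variation of $V^{12}$ is $2a(X^{12})\,dt$, where $a(x)=2\nu+2\sum_nq_n(1-\cos nx)$.

The first lemma says that the forcing separates the velocities of two particles, however strong the interaction is.

**Lemma 3.1.** *Let $\Theta(t)=\mathbb E\,(1+|V^{12}_t|^2)^{-1}$. For $T\ge1$,*

$$
\int_0^T\Theta(t)\,dt\le CT^{11/12}.
$$

*Proof.* Fix $0<|\eta|\le1$ and put $h(v)=\cos\eta v$. Since $h'$ is odd, Itô's formula and exchangeability give

$$
\frac d{dt}\mathbb E\,h(V^{12})=\mathbb E\big[a(X^{12})h''(V^{12})\big]+2\gamma\,\mathbb E\big[h'(V^{12})K(X^{13})\big].
$$

Exchange particles 1 and 3 in the last term. As $K$ is odd, this term equals

$$
\gamma\,\mathbb E\big[(h'(V^{12})-h'(V^{32}))K(X^{13})\big]=\gamma\,\mathbb E\big[K(X^{13})V^{13}\,\Sigma\big],
$$

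where

$$
\Sigma=\int_0^1h''\big(\theta V^1+(1-\theta)V^3-V^2\big)\,d\theta .
$$

Along the motion, $K(X^{13})V^{13}=-\frac d{dt}U(X^{13})$ for almost every $t$. The function $\Sigma$ is bounded, and its first and second derivatives in the velocities are $O(|\eta|^3)$. Hence

$$
\frac d{dt}\mathbb E\big[h(V^{12})+\gamma U(X^{13})\Sigma\big]=-\eta^2\,\mathbb E\big[a(X^{12})\cos\eta V^{12}\big]+O(|\eta|^3).
$$

The expectation on the left is bounded. Together with the trivial bound $CT$, this yields

$$
\int_0^T\mathbb E\big[a(X^{12})\cos\eta V^{12}\big]\,dt\le C\min\{T,\eta^{-2}\}+C|\eta|T .
$$

For $R\ge1$, integrate this inequality against $R(1-R|\eta|)_+\,d\eta$. The cosine transform of this weight is nonnegative, and it is bounded below on $|v|\le R$. With $R=T^{1/4}$ we obtain

$$
\int_0^T\mathbb E\big[a(X^{12})\mathbf 1_{\{|V^{12}|\le R\}}\big]\,dt\le C\big(R\sqrt T+T/R\big)\le CT^{3/4}.
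$$

Some $q_n$ is positive, so the set $\{a\le\delta^2\}$ has measure at most $C\delta$. The density bound for the pair gives

$$
\Theta\le R^{-2}+C\delta+\delta^{-2}\,\mathbb E\big[a(X^{12})\mathbf 1_{\{|V^{12}|\le R\}}\big].
$$

Now take $\delta=T^{-1/12}$ and integrate in time. ∎

Particles with different velocities pass each other. This makes the density uniform and empties the low frequencies.

**Lemma 3.2.** *For $T\ge1$,*

$$
\int_0^T\Big(\mathbb E\big[\|\rho-\bar\rho\|_{L^2}\|\rho\|_{L^2}\big]+\mu_t\big(\langle\zeta\rangle^{-1}\big)\Big)\,dt\le CT^{95/96}. \tag{3.1}
$$

*Proof.* Let $F_J\ge0$ be the Fejér kernel of order $J$, with integral one, and put $K_J=K*F_J$. Then $|K_J|\le1/2$ and $K_J'=F_J-\bar\rho$. For $0<\epsilon\le1$ consider

$$
\phi(x,v)=K_J(x)\,\frac{v}{v^2+\epsilon^2}.
$$

We have $|\phi|\le C/\epsilon$ and $|\partial_v\phi|+|\partial_v^2\phi|\le C\epsilon^{-3}(1+v^2)^{-1}$. In addition,

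$$
v\,\partial_x\phi\ge K_J'(x)-F_J(x)\frac{\epsilon^2}{v^2+\epsilon^2}.
$$

Evaluated at $(X^{12},V^{12})$, the last term has expectation at most $\pi M\epsilon$. Itô's formula for $\phi(X^{12},V^{12})$ and Lemma 3.1 therefore give

$$
\int_0^T\mathbb E\,K_J'(X^{12})\,dt\le C\big(\epsilon T+\epsilon^{-1}+\epsilon^{-3}T^{11/12}\big).
$$

The integrand equals $\frac1{2\pi}\sum_{k\ne0}(1-|k|/J)_+\,\mathbb E|\rho_k|^2$. It increases to $\mathbb E\|\rho-\bar\rho\|_{L^2}^2$ as $J\to\infty$. Taking $\epsilon=T^{-1/48}$, we find

$$
\int_0^T\mathbb E\|\rho-\bar\rho\|_{L^2}^2\,dt\le CT^{47/48}.
$$

The bound for the first term in (3.1) follows by the Cauchy–Schwarz inequality.

For the second term, use $\mathbb E|\hat f|^2=\mathbb E\cos(kX^{12}+\eta V^{12})$. For $R\ge1$ this gives

$$
\int e^{-|\eta|/R}\,\mathbb E|\hat f(t,k,\eta)|^2\,d\eta=\mathbb E\,\frac{2R\cos kX^{12}}{1+R^2|V^{12}|^2}\le2R\,\Theta(t).
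$$

Thus $\mu_t\{|\zeta|\le R\}\le CR^2\Theta(t)$. Since $\mu_t(1)\le M$, we get $\mu_t(\langle\zeta\rangle^{-1})\le M/R+CR^2\Theta(t)$. With $R=T^{1/36}$, the time integral is at most $CT^{35/36}$. ∎

## 4 Transport of the spectrum

### 4.1 The balance law

We test the spectrum with real functions $m(t,k,\eta)$, defined for $t\in[0,T]$, $k\in\mathbb R$ and $\eta\ne0$.

**Definition 4.1.** Such a function is an *admissible symbol with constant $A$* if it is smooth and vanishes for large $|\zeta|$, if $m$, $\partial_tm$ and $k\partial_\eta m$ are bounded, and if

$$
|\partial_k^jm|\le A|\zeta|^{-j},\qquad j=1,2,3 .
$$

An admissible symbol may jump at $\eta=0$. For $k\neq0$ we put

$$
[m](t,k)=\operatorname{sgn}(k)\,\big(m(t,k,0-)-m(t,k,0+)\big).
$$

The jump will be tested against the measure

$$
\jmath_t=\frac1{4\pi^2}\sum_{k\ne0}|k|\,\mathbb E|\rho_k|^2\,\delta_{(k,0)} .
$$

We first estimate the contribution of the self-consistent field.

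**Lemma 4.2.** *If $m$ is admissible with constant $A$, then*

$$
\Big|\sum_k\int m\,\operatorname{Re}\big(i\eta\,\widehat{Ef}\;\overline{\hat f}\,\big)\,d\eta\Big|\le CA\,\|\rho-\bar\rho\|_{L^2}\|\rho\|_{L^2}.
$$

*Proof.* Fix $t$ and $\eta\ne0$. Put $g(x)=\int e^{-i\eta v}f(t,x,v)\,dv$, and let $m(D)$ be the self-adjoint Fourier multiplier in $x$ with symbol $m(t,\cdot,\eta)$. Up to a constant, the modulus of the sum over $k$ equals

$$
|\eta|\,\big|\big((m(D)E-Em(D))g,\,g\big)_{L^2(\mathbb T)}\big| . \tag{4.1}
$$

The operator $m(D)$ is convolution on the line with $\check m(y)=\frac1{2\pi}\int e^{iky}m\,dk$, and $|y\check m(y)|=\frac1{2\pi}|\int e^{iky}\partial_km\,dk|$.

Two integrations by parts bound the last expression by $CA(\eta y)^{-2}$. If $|\eta y|\le1$, we instead split the integral at $|k|=1/|y|$ and integrate by parts once in the outer part. This gives the bound $CA(1+|\log|\eta y||)$. Hence

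$$
|y\check m(y)|\le CA\,\Xi(\eta y),\qquad \Xi(s)=\min\{|s|^{-1/2},s^{-2}\}.
$$

Put $H=\mathcal M(\partial_xE)$, so that $|E(x-y)-E(x)|\le2|y|H(x)$. Then (4.1) is at most

$$
CA\int_{\mathbb T}\int_{\mathbb R}|\eta|\,\Xi(\eta y)\,H(x)\,\big(|g(x)|^2+|g(x-y)|^2\big)\,dy\,dx\le CA\int_{\mathbb T}(H+\mathcal MH)\,|g|^2\,dx .
$$

We now integrate in $\eta$. By Plancherel's theorem, $\int|g|^2d\eta=2\pi\int f^2dv\le2\pi M\rho(x)$. The claim follows from the $L^2$ bound for $\mathcal M$. ∎

At high frequency the remaining terms of (2.2) act through the operator

$$
\mathcal L=-k\,\partial_\eta+\kappa\,\eta^2\partial_k^2 ,
$$

which we always apply pointwise on $\{\eta\ne0\}$.

**Lemma 4.3.** *Let $m$ be admissible with constant $A$. For $T\ge1$ and $0\le t_1\le t_2\le T$,*

$$
\begin{aligned}
&\mu_{t_2}(m)-\mu_{t_1}(m)+2\nu\int_{t_1}^{t_2}\mu_t(\eta^2m)\,dt\\
&\qquad=\int_{t_1}^{t_2}\Big(\mu_t\big((\partial_t+\mathcal L)m\big)+\jmath_t([m])\Big)dt+O(AT^{95/96}).
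\end{aligned}\tag{4.2}
$$

*Moreover, for all $t\ge0$,*

$$
\mu_t(1)+2\nu\int_0^t\mu_s(\eta^2)\,ds=\|f_0\|_{L^2}^2. \tag{4.3}
$$

*Proof.* Apply Itô's formula to $|\hat f|^2$ using (2.2) and the identity

$$
\sum_j|\widehat{\sigma_jf}(k,\eta)|^2=\sum_nq_n\big(|\hat f(k+n,\eta)|^2+|\hat f(k-n,\eta)|^2\big).
$$

Multiply by $m$, sum in $k$, integrate in $\eta$, and take expectations. The stochastic integral has mean zero, since $m$ has bounded support and $|\hat f|\le1$. The other terms are as follows.

Integration by parts on $\eta>0$ and on $\eta<0$ turns the transport term into $\mu_t(-k\partial_\eta m)+\jmath_t([m])$. The collisions give $-2\nu\mu_t(\eta^2m)$. By Lemmas 4.2 and 3.2, the field contributes $O(AT^{95/96})$ after integration in time.

The noise gives $\mu_t\big(\eta^2\sum_nq_n\Delta_nm\big)$, where $\Delta_nm=m(k+n)+m(k-n)-2m(k)$. The bound on $\partial_k^2m$ always gives

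$$
\eta^2|\Delta_nm-n^2\partial_k^2m|\le2An^2 .
$$

If $n\le|\zeta|/2$, Taylor's formula improves this to $CAn^3/|\zeta|$. So the left side is at most $CAn^3\langle\zeta\rangle^{-1}$ in all cases. By Lemma 3.2 we may replace the noise term by $\mu_t(\kappa\eta^2\partial_k^2m)$, at a cost of $O(AT^{95/96})$. This proves (4.2).

For (4.3), put $\ell=\log\langle\zeta\rangle$ and take $m=\Psi(\ell/S)$. Here $\Psi$ is a smooth nonincreasing cutoff on $[0,\infty)$ that equals one near zero. Then $[m]=0$, while $A$ and $\mathcal Lm$ are $O(1/S)$. Let $S\to\infty$ with $T$ fixed, and use monotone convergence. ∎

### 4.2 The direction of the wave vector

Let $u=-k/\eta$ denote the slope of the wave vector. For a function $G$ of the slope,

$$
\mathcal L\,G(u)=\kappa G''(u)-u^2G'(u).
$$

A direct computation with $\ell=\log\langle\zeta\rangle$ also gives

$$
\mathcal L\ell=\chi(u)+O(\langle\zeta\rangle^{-1}),\qquad \chi=w+\kappa w',\qquad w(u)=\frac u{1+u^2}. \tag{4.4}
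$$

Let $\mathcal S$ be the class of smooth functions on $\mathbb R$ with $|\varphi^{(j)}(u)|\le C_j\langle u\rangle^{-j}$ for all $j\ge0$. It contains the constants and $\chi$. We write $\bar\varphi=\int\varphi\,p\,du$.

**Lemma 4.4.** *The function $p$ in (1.2) is a probability density, and $\bar\chi=\lambda$. For every $\varphi\in\mathcal S$ there is a smooth function $Y=Y[\varphi]$ such that*

$$
\kappa Y'-u^2Y=-\varphi,\qquad |Y^{(j)}(u)|\le C_j\langle u\rangle^{-2-j},\qquad \int_{\mathbb R}Y\,du=\tau\bar\varphi. \tag{4.5}
$$

*Proof.* Define

$$
Y(u)=\frac1\kappa\int_0^\infty\varphi(u+r)\,e^{-\phi(u,r)}\,dr,\qquad \phi(u,r)=\frac{(u+r)^3-u^3}{3\kappa}.
$$

The differential equation follows by substituting $u'=u+r$ and differentiating.

We have $\phi\ge cr(u^2+r^2)$. In terms of $s=r\langle u\rangle^2$ this gives $\phi\ge cs-C$. We also have

$$
|\partial_u\phi|\le C(s+s^2)\langle u\rangle^{-1},\qquad |\partial_u^2\phi|\le Cs\langle u\rangle^{-2},\qquad \partial_u^3\phi=0,
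$$

and $|\varphi^{(j)}(u+r)|\le C_j\langle s\rangle^j\langle u\rangle^{-j}$. Since $dr=\langle u\rangle^{-2}ds$, differentiation under the integral proves the bounds in (4.5).

Next,

$$
\kappa\,\phi(u-r,r)=\kappa\,\phi(-u,r)=r(u-r/2)^2+r^3/12 .
$$

Fubini's theorem then gives $\int Y=\tau\bar\varphi$. The same identity shows that $p(u)=Y[1](-u)/\tau$. Hence $p=O(\langle u\rangle^{-2})$ and

$$
\kappa p'+u^2p=1/\tau. \tag{4.6}
$$

By (1.2), $p$ is a mixture of Gaussian densities with means $r/2$. The mixing measure is $\tau^{-1}\sqrt{\pi/\kappa}\;r^{-1/2}e^{-r^3/12\kappa}\,dr$. We use

$$
\int_0^\infty r^{\alpha-1}e^{-r^3/12\kappa}\,dr=\tfrac13(12\kappa)^{\alpha/3}\,\Gamma(\alpha/3).
$$

The case $\alpha=1/2$ and the definition of $\tau$ show that the total mass is one. The case $\alpha=3/2$ shows that the average of $r/2$ is

$$
\tfrac12(12\kappa)^{1/3}\,\frac{\Gamma(1/2)}{\Gamma(1/6)}=\lambda .
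$$

Finally, integrate by parts and use (4.6) and the oddness of $w$. This gives

$$
\bar\chi=\lim_{R\to\infty}\int_{-R}^Rw\,\big(p+u^2p-1/\tau\big)\,du=\int_0^\infty u\,\big(p(u)-p(-u)\big)\,du .
$$

The last integrand is nonnegative for each Gaussian in the mixture. By Tonelli's theorem the integral is the average of their means, which is $\lambda$. ∎

We can now show that the slope has distribution $p$ in time average, and that the spectrum crosses the line $\eta=0$ at rate $1/\tau$.

**Lemma 4.5.** *Let $\psi(t,s)$ be smooth on $[0,T]\times[0,\infty)$ and zero for large $s$. Suppose that*

$$
|\psi|\le1,\qquad |\partial_t\psi|+\sum_{j=1}^3|\partial_s^j\psi|\le\epsilon\le1 .
$$

*Write $\psi$ also for $\psi(t,\ell(\zeta))$. For $\varphi\in\mathcal S$, $T\ge1$ and any interval $J\subseteq[0,T]$,*

$$
\int_J\mu_t\big(\psi\,\varphi(u)\big)\,dt=\bar\varphi\,\tau\int_J\jmath_t(\psi)\,dt+O(\epsilon T+T^{95/96}), \tag{4.7}
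$$

$$
\int_J\mu_t\big(\psi\,(\varphi(u)-\bar\varphi)\big)\,dt=O(\epsilon T+T^{95/96}). \tag{4.8}
$$

*Estimate (4.8) also holds with $\psi=1$ and $\epsilon=0$.*

*Proof.* Put $G(u)=\int_0^uY[\varphi]$ and $m=\psi\,G(-k/\eta)$. By (4.5), $G$ and $k\partial_\eta G=u^2Y$ are bounded, and

$$
|\partial_k^jG|\le C|\eta|^{-j}\langle u\rangle^{-1-j}\le C|\zeta|^{-j},\qquad j=1,2,3 .
$$

Thus $m$ is admissible with $A\le C$, and

$$
(\partial_t+\mathcal L)m=-\psi\,\varphi(u)+O(\epsilon).
$$

For $k>0$, the slope $u$ tends to $\pm\infty$ as $\eta\to0\mp$. For $k<0$ the signs are reversed. In both cases

$$
[m]=\psi\,\big(G(+\infty)-G(-\infty)\big)=\tau\bar\varphi\,\psi .
$$

The left side of (4.2) is $O(1)$ by (4.3), so (4.2) gives (4.7). Applying (4.7) to $\varphi-\bar\varphi$ gives (4.8). For the last claim, take $\psi=\Psi(s/S)$ as in the proof of (4.3) and let $S\to\infty$. ∎

## 5 The cascade

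### 5.1 Proof of Theorem 1.3

Put $S=T^{0.99}$. Since $95/96<0.99$, we have $T^{95/96}=o(S)$. All limits below are taken as $T\to\infty$ and are uniform in $\nu$.

**Step 1:** *Location of the spectrum.* Choose $\Psi\in C_c^\infty((-1,1))$ with $0\le\Psi\le1$ and $\Psi(0)=1$. Let

$$
m=\Psi\Big(\frac{\ell-\lambda t}{S}\Big).
$$

This symbol is admissible with $A\le C/S$, and $[m]=0$. By (4.4),

$$
(\partial_t+\mathcal L)m=\frac1S\,\Psi'\Big(\frac{\ell-\lambda t}S\Big)\big(\chi(u)-\lambda\big)+O\Big(\frac1{S\langle\zeta\rangle}+\frac1{S^2}\Big).
$$

Recall that $\bar\chi=\lambda$. We apply (4.8) to the first term, with $\psi$ a constant multiple of $\Psi'((s-\lambda t)/S)$ and $\epsilon=C/S$. We apply Lemma 3.2 to the remainder. The right side of (4.2) is then

$$
O\big(T/S^2+T^{95/96}/S\big)=o(1).
$$

Also $\mu_0(m)\to\|f_0\|_{L^2}^2$ by dominated convergence. Subtracting (4.2) from (4.3) yields

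$$
\sup_{t\le T}\Big(\mu_t(1-m)+2\nu\int_0^t\mu_s\big(\eta^2(1-m)\big)\,ds\Big)=o(1). \tag{5.1}
$$

Since $1-m\ge0$, with $1-m=1$ where $|\ell-\lambda t|>S$, this proves (i).

**Step 2:** *The dissipation time.* Fix $\delta>0$. We claim that, uniformly in $t\in[0,T]$,

$$
\mu_t(1)=\begin{cases}\|f_0\|_{L^2}^2+o(1),&t\le t_\nu-\delta T,\\ o(1),&t\ge t_\nu+\delta T.\end{cases}\tag{5.2}
$$

For $\nu=0$ this is (4.3), so let $\nu>0$.

Suppose first that $t\le t_\nu-\delta T$. On the support of $m$, at all times up to $t$,

$$
\nu\eta^2\le\nu e^{2\lambda t+2S}\le e^{-2\lambda\delta T+2S}.
$$

Together with (5.1), this shows that the dissipation up to time $t$ is $o(1)$. The first case follows from (4.3).

For the second case, we may assume that $J=[t_\nu+\delta T/2,\ t_\nu+\delta T]$ lies in $[0,T]$. Choose $R$ and $\varphi\in\mathcal S$ with $0\le\varphi\le1$, $\varphi=1$ on $\{|u|\ge R\}$ and $\bar\varphi\le1/2$. By (4.8) with $\psi=1$,

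$$
\frac12\int_J\mu_t(1)\,dt\le\int_J\mu_t\{|u|\le R\}\,dt+o(T).
$$

By (i), for $t\in J$ all but $o(1)$ of the mass of $\mu_t$ lies in the region

$$
\langle\zeta\rangle^2\ge\nu^{-1}e^{\lambda\delta T-2S}.
$$

If also $|u|\le R$, then $\langle\zeta\rangle^2\le1+(1+R^2)\eta^2$, and hence $\nu\eta^2\ge1$ for large $T$. Using (4.3), we obtain

$$
\int_J\mu_t\{|u|\le R\}\,dt\le\nu\int_J\mu_t(\eta^2)\,dt+o(T)=o(T).
$$

So $\mu_t(1)$ has average $o(1)$ over $J$. It is nonincreasing by (4.3), which proves the second case.

Taking $T=2t_\nu$ in (5.2), with $\delta/2$ in place of $\delta$, gives (ii).

**Step 3:** *The spectra.* Put

$$
t_*=\lambda^{-1}\log N_*=\min\{\lambda^{-1}\log N,\ T,\ t_\nu\}.
$$

Choose smooth functions $\psi_\pm(s)$ with values in $[0,1]$ and with their first three derivatives $O(1/S)$, as follows:

- $\psi_-=1$ for $s\le\log N-S$, and $\psi_-=0$ for $s\ge\log N$;
- $\psi_+=1$ for $s\le\log N+1$, and $\psi_+=0$ for $s\ge\log N+1+S$.

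Then

$$
\psi_-(\ell)\le\mathbf 1_{\{|\zeta|\le N\}}\le\psi_+(\ell). \tag{5.3}
$$

Fix $\delta>0$. By (i) and (5.2), we have $\mu_t(\psi_\pm)=\|f_0\|_{L^2}^2+o(1)$ for $t\le t_*-\delta T$. For $t_*+\delta T\le t\le T$ they give $\mu_t(\psi_\pm)=o(1)$. Both estimates are uniform in $N$. As $\delta$ is arbitrary,

$$
\int_0^T\mu_t(\psi_\pm)\,dt=\|f_0\|_{L^2}^2\,t_*+o(T).
$$

Now (4.8) gives, for each $\varphi\in\mathcal S$,

$$
\int_0^T\mu_t\big(\psi_\pm\,\varphi(u)\big)\,dt=\bar\varphi\,\|f_0\|_{L^2}^2\,t_*+o(T).
$$

The indicator function of $I$ lies between two nonnegative functions in $\mathcal S$ whose averages are arbitrarily close to $\int_Ip$. With (5.3), this proves (1.3).

Similarly, (4.7) with $\varphi=1$ gives

$$
\int_0^T\jmath_t(\psi_\pm)\,dt=\|f_0\|_{L^2}^2\,\frac{t_*}\tau+o(T).
$$

Since $\lambda\tau=\pi/\sqrt3$, this and (5.3) prove (1.4). Finally, $E_k=\gamma\rho_k/(2\pi ik)$ for $k\ne0$, which gives (1.5). ∎

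### 5.2 Proof of Theorem 1.4

Fix a starting point $z$ and a vector $e\ne0$. Put $(\xi_1,\xi_2)=D\Phi_t(z)e$. Differentiating (2.3) and returning to the variable $V$, we get

$$
d\xi_1=\xi_2\,dt,\qquad d\xi_2=\xi_1\,\big(\partial_xE(t,X_t)\,dt+dN_t\big),\qquad N_t=\sum_j\int_0^t\sigma_j'(X_s)\,d\beta^j_s .
$$

The martingale $N$ has quadratic variation $2\kappa t$. Where $\xi_1\ne0$, the slope $u=\xi_2/\xi_1$ satisfies

$$
du=(\partial_xE-u^2)\,dt+dN,\qquad d\log|\xi_1|=u\,dt .
$$

Let $Y=Y[\chi-\lambda]$ and $G(u)=\int_0^uY$. By Lemma 4.4, $G$ is bounded and $G(+\infty)=G(-\infty)$. Therefore

$$
H=\log|\xi|+G(u)=\log|\xi_1|+\tfrac12\log(1+u^2)+G(u)
$$

extends to a continuous function of $\xi\ne0$. Where $\xi_1\ne0$, Itô's formula and (4.5) give

$$
dH=\lambda\,dt+(w+Y)(u)\,\big(\partial_xE(t,X_t)\,dt+dN_t\big). \tag{5.4}
$$

The zeros of $\xi_1$ are isolated, because $\dot\xi_1=\xi_2\neq0$ there. Since $H$ is continuous, the integrated form of (5.4) holds for all times.

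The function $w+Y$ is bounded, so the stochastic integral in (5.4) is almost surely $o(t)$. For the term containing the field, Lemma 3.2 gives

$$
\mathbb E\int f_0(z)\int_0^T|\partial_xE(t,X_t)|\,dt\,dz=|\gamma|\;\mathbb E\int_0^T\!\!\int_{\mathbb T}|\rho-\bar\rho|\,\rho\,dx\,dt\le CT^{95/96}.
$$

Divide by $T$ and sum over $T=2^n$. It follows that, almost surely and for almost every $z$ with $f_0(z)>0$,

$$
\int_0^t|\partial_xE(s,X_s)|\,ds=o(t).
$$

Thus, for any deterministic measurable choice $e=e(z)\neq0$, almost surely

$$
\frac1t\log|D\Phi_t(z)e(z)|\to\lambda\quad\text{for almost every such }z .
$$

Taking the two coordinate vectors proves the first assertion.

The set $\{\nabla f_0\ne0\}$ has positive measure. It lies in $\{f_0>0\}$, because $f_0\ge0$. On this set take $e=\nabla^\perp f_0$. Since $\det D\Phi_t=1$,

$$
|\nabla f(t)|(\Phi_t(z))=|D\Phi_t(z)\nabla^\perp f_0(z)| .
$$

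For each $\delta>0$ there is almost surely a set of positive measure on which the right side exceeds $e^{(\lambda-\delta)t}$, for all $t$ beyond a common time. The flow preserves area, so the lower bound for $\|\nabla f(t)\|_{L^r}$ follows. ∎

## References

[AS18] T. Adkins, A. A. Schekochihin. A solvable model of Vlasov-kinetic plasma turbulence in Fourier–Hermite phase space. *J. Plasma Phys.* 84 (2018); arXiv:1709.03203.

[Bat59] G. K. Batchelor. Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1. *J. Fluid Mech.* 5 (1959).

[BBP22a] J. Bedrossian, A. Blumenthal, S. Punshon-Smith. Lagrangian chaos and scalar advection in stochastic fluid mechanics. *J. Eur. Math. Soc.* 24 (2022).

[BBP22b] J. Bedrossian, A. Blumenthal, S. Punshon-Smith. The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number. *Comm. Pure Appl. Math.* 75 (2022).

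[BP22] J. Bedrossian, S. Papathanasiou. The Vlasov–Poisson and Vlasov–Poisson–Fokker–Planck systems in stochastic electromagnetic fields: local well-posedness. arXiv preprint (2022).

[Bon87] J.-M. Bony. Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace. *Journées Équations aux dérivées partielles* (1987).

[CDL08] G. Crippa, C. De Lellis. Estimates and regularity results for the DiPerna–Lions flow. *J. Reine Angew. Math.* 616 (2008).

[DFV14] F. Delarue, F. Flandoli, D. Vincenzi. Noise prevents collapse of Vlasov–Poisson point charges. *Comm. Pure Appl. Math.* 67 (2014).

[DG84] B. Derrida, E. Gardner. Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions. *J. Physique* 45 (1984).

[DGP25] T. D. Drivas, L. Galeati, U. Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

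[Eyi18] G. L. Eyink. Cascades and dissipative anomalies in nearly collisionless plasma turbulence. *Phys. Rev. X* 8 (2018); arXiv:1803.03691.

[FL60] H. L. Frisch, S. P. Lloyd. Electron levels in a one-dimensional random lattice. *Phys. Rev.* 120 (1960).

[GLP26] L. Galeati, E. Luongo, U. Pappalettera. Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

[GY25] B. Gess, I. Yaroslavtsev. Stabilization by transport noise and enhanced dissipation in the Kraichnan model. *J. Evol. Equ.* 25 (2025).

[Hal65] B. I. Halperin. Green's functions for a particle in a one-dimensional random potential. *Phys. Rev.* 139 (1965).

[JLT22] P.-E. Jabin, H.-Y. Lin, E. Tadmor. Commutator method for averaging lemmas. *Anal. PDE* 15 (2022).

[Kha67] R. Z. Khasminskii. Necessary and sufficient conditions for the asymptotic stability of linear stochastic systems. *Theory Probab. Appl.* 12 (1967).

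[Lég18] F. Léger. A new approach to bounds on mixing. *Math. Models Methods Appl. Sci.* 28 (2018).

[MV11] C. Mouhot, C. Villani. On Landau damping. *Acta Math.* 207 (2011).

[N+24] M. L. Nastac, R. J. Ewart, W. Sengupta, A. A. Schekochihin, M. Barnes, W. D. Dorland. Phase-space entropy cascade and irreversibility of stochastic heating in nearly collisionless plasma turbulence. *Phys. Rev. E* 109 (2024); arXiv:2310.18211.

[N+25] M. L. Nastac et al. Universal fluctuation spectrum of Vlasov–Poisson turbulence. arXiv:2503.17278.

[Ste70] E. M. Stein. *Singular Integrals and Differentiability Properties of Functions.* Princeton University Press, 1970.
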